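\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{cleveref}
\numberwithin{equation}{section}

\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}

\def\R{\mathbb R}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Small eigenvalues of Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $\lambda<1/4$, we show that a closed Einstein four-manifold $M$ with $\Ric=-g$
has at most $C(\lambda)\chi(M)$ Laplace eigenvalues in $[0,\lambda]$.
The threshold $1/4$ and the linear growth in $\chi(M)$ are both optimal.
\end{abstract}

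\maketitle

\section{Introduction}
\label{intro}

On a hyperbolic surface, the topology limits the number of eigenvalues of the Laplacian below $1/4$.
We prove a result of this kind in dimension four.
For a closed Riemannian manifold $M$, let
\[ 0=\lambda_0<\lambda_1\le\lambda_2\le\dots \]
be the eigenvalues of the Laplacian $\Delta=-\operatorname{div}\nabla$, repeated according to multiplicity,
and let $N(M,\lambda)$ be the number of those which lie in $[0,\lambda]$.
If $M$ is only complete, $N(M,\lambda)$ denotes the dimension of the spectral subspace of $[0,\lambda]$.

Buser \cite{Bu2} and Schmutz \cite{Sc} bounded $N(S,1/4)$ linearly in the genus
of a closed hyperbolic surface $S$.
Otal and Rosas \cite{OR} found the optimal estimate
\begin{equation}\label{or}
  N(S,1/4)\le-\chi(S).
\end{equation}
Ballmann, Matthiesen, and Mondal \cite{BMM} extended it to all smooth metrics on $S$,
with the bottom of the spectrum of the universal covering in place of $1/4$.

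In dimensions at least three, the metric has to be restricted.
Any finite part of the spectrum can be prescribed \cite{CdV},
even under a negative upper bound for the Ricci curvature \cite{Lo}.
Previous work has mainly assumed negative sectional curvature.
Under a pinching condition, Buser, Colbois, and Dodziuk \cite{BCD}
bounded the number of small eigenvalues linearly in the volume;
see also \cite{Ha} and the recent article \cite{BP} of Ballmann and Polymerakis.

Hyperbolic surfaces are also the two-dimensional solutions of the Einstein equation $\Ric=-g$.
In dimension four, the solutions include the K\"ahler--Einstein metrics of Aubin and Yau
on all complex surfaces with ample canonical bundle, many of which are simply connected.
Their sectional curvature need not have a sign.
Even on a fixed manifold, curvature and diameter may be unbounded,
and the injectivity radius may tend to zero.
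Our main result is that a topological bound holds nevertheless, with the same threshold as in \eqref{or}.

\begin{thm}\label{theo}
For any $\lambda<1/4$, there is a constant $C(\lambda)$ such that
every closed four-manifold $M$ with $\Ric=-g$ satisfies
\begin{equation*}
  N(M,\lambda)\le C(\lambda)\,\chi(M).
\end{equation*}
More generally, $N(M,\lambda)\le C(\lambda)\int_M|\Rm|^2$
for every complete four-manifold $M$ with $\Ric=-g$.
\end{thm}

As far as we know, no bound for $N(M,\lambda)$ in terms of the topology of $M$
was available for any fixed $\lambda>0$, even for K\"ahler--Einstein metrics.

To see that Theorem \ref{theo} is sharp, let $M=S\times S'$ be a product of closed hyperbolic surfaces.
Then $\Ric=-g$ and $\chi(M)=\chi(S)\chi(S')$.
Pinching pants decompositions of both factors produces $\chi(M)$ arbitrarily small eigenvalues.
Pinching a single geodesic produces arbitrarily many eigenvalues below any given $\lambda>1/4$;
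see \cite[Section 8.1]{Bu2}.
Thus the linear growth cannot be improved, and there is no topological bound above $1/4$.

For a minimal surface of general type, Noether's inequality gives $\chi\le5c_1^2+36\le41c_1^2$.
Hence Theorem \ref{theo} has the following two immediate consequences.

\begin{cor}
The K\"ahler--Einstein metric with $\Ric=-g$ on a compact complex surface $M$
with ample canonical bundle satisfies $N(M,\lambda)\le41\,C(\lambda)\,c_1^2(M)$ for all $\lambda<1/4$.
\end{cor}

\begin{cor}
The essential spectrum of a complete four-manifold with $\Ric=-g$
and square integrable curvature is contained in $[1/4,\infty)$.
\end{cor}

The heart of the proof is an estimate which holds in all dimensions.
For an open set $\Omega\subseteq M$, let $\lambda_0(\Omega)$ be the infimum of
$\int|\nabla f|^2/\int f^2$ over all non-zero $f\in C^\infty_c(\Omega)$.

\begin{thm}\label{thin}
Given $n\ge2$, $\Lambda>0$, and $\lambda<1/4$, there are $v,R>0$ with the following property.
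Let $M$ be a complete $n$-manifold with $\Ric=-g$ and $\Omega\subseteq M$ be open.
Assume that
\begin{equation*}
  |\Rm|(x)\le\Lambda \quad\text{and}\quad \vol B(x,1)\le v
  \quad\text{whenever $d(x,\Omega)\le R$.}
\end{equation*}
Then $\lambda_0(\Omega)\ge\lambda$.
\end{thm}

In dimension four, the $\ve$-regularity theorem of Cheeger and Tian \cite{CT}
shows that the assumptions of Theorem \ref{thin} hold away from at most $C\chi(M)$ balls of bounded radius.
This leads to Theorem \ref{theo}.
We also obtain the next two results.

\begin{cor}\label{corvol}
If $M$ is a complete $n$-manifold with $\Ric=-g$ and $|\Rm|\le\Lambda$,
then $N(M,\lambda)\le C(n,\Lambda,\lambda)\vol M$ for all $\lambda<1/4$.
\end{cor}

\begin{cor}\label{cordec}
For any $0<a<1$, there is a constant $C$ such that every complete four-manifold $M$
with $\Ric=-g$ and $\mathcal E=\int_M|\Rm|^2<\infty$
contains a set $P$ of at most $C\mathcal E$ points with
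\begin{equation*}
  \vol\{x\in M\mid d(x,P)\ge t\}\le C\mathcal E e^{-at} \quad\text{for all $t\ge0$.}
\end{equation*}
\end{cor}

Products of closed and cusped hyperbolic surfaces show that no rate $a>1$ is possible.

Let us explain the idea behind Theorem \ref{thin}.
Suppose that $X$ is a Killing field without zeros
and that $u=e^{\psi/2}$ is an $X$-invariant solution of $\Delta u=\lambda u$.
Then
\begin{equation}\label{model}
  (-\Delta+\nabla_{\nabla\psi})\big(\tfrac12|\nabla\psi|^2+2\psi+2\log|X|\big)\ge1-4\lambda.
\end{equation}
Hence $\lambda\ge1/4$ if the function in brackets has a local maximum.
A collapsed region of bounded curvature carries approximate Killing fields, but only locally.
They may have zeros and monodromy, they need not commute, and their number changes from place to place.
Moreover, there is no bound on the diameter of the region.
We replace $\log|X|$ by a globally defined function,
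obtained by counting short geodesic loops and averaging the logarithm of the count over a long range of scales.
In the limit, it is supported from below by an average of regularized logarithmic orbit volumes
of abelian algebras of Killing fields.
This suffices for the maximum principle.

Several ingredients go back to earlier work.
The passage from short loops to Killing fields is due to Fukaya \cite{Fu},
and the commutator estimate comes from the theory of almost flat manifolds \cite{BK}.
Rong \cite{Ro} applied Bochner's formula to orbit volumes
to exclude collapse with bounded curvature and diameter in negative Ricci curvature; see also \cite{NT}.
The function in \eqref{model} is a relative of Perelman's entropy density \cite{Pe}.
B\"ohm and Lafuente \cite{BL} use a similar combination of a logarithmic volume and a squared norm,
also with a drift Laplacian, for Einstein manifolds with a cocompact group action.

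In two respects, Theorem \ref{theo} falls short of \eqref{or}.
The constant $C(\lambda)$ is not explicit, and we do not know whether it stays bounded as $\lambda\to1/4$.

\section{Approximate orbit volumes}
\label{secorb}

In this section, $B$ is a connected $n$-manifold with $\Ric=-g$, not necessarily complete,
on which $|\Rm|$ and $|\nabla\Rm|$ are bounded.
The letter $c$ denotes constants which depend only on $n$ and these bounds.
We fix $0<\ve\le1$.
It is important that $c$ does not depend on $\ve$.

Let $\mathfrak k$ be the space of Killing fields on $B$.
Recall that $\dim\mathfrak k\le n(n+1)/2$ and that $\nabla^2X$ is a contraction of $\Rm$ and $X$,
for any $X\in\mathfrak k$. Thus
\begin{equation}\label{kill}
  |\nabla^2X|\le c|X| \quad\text{and}\quad |\nabla^3X|\le c(|X|+|\nabla X|).
\end{equation}
Each $z\in B$ defines a Euclidean norm on $\mathfrak k$ by
\begin{equation}\label{normz}
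  |X|_z^2=|X(z)|^2+\ve^2|\nabla X(z)|^2.
\end{equation}
For a linear subspace $H\subseteq\mathfrak k$,
let $G(z)$ be the Gram matrix of a fixed basis of $H$ with respect to \eqref{normz}, and set
\begin{equation*}
  w_H=\tfrac12\log\det G.
\end{equation*}
This function is smooth, even where fields from $H$ vanish.
A change of basis changes it by a constant.
For $H=0$, we set $w_H=0$.
We also set
\begin{equation*}
  h_H(z)=\sum\nolimits_aX_a(z)\otimes X_a(z),
\end{equation*}
where $(X_a)$ is a basis of $H$ which is orthonormal for $|\cdot|_z$.
Then $h_H$ is a positive semidefinite symmetric tensor of trace at most $\dim H$.

\begin{lem}\label{lemorb}
Let $H\subseteq\mathfrak k$ be abelian,
and let $\psi$ be a smooth function with $X\psi=0$ for all $X\in H$. Then
\begin{equation*}
  -\Delta w_H\ge\dim H-c\ve^2
  \quad\text{and}\quad
  \big|\la\nabla w_H,\nabla\psi\ra-\la h_H,\nabla^2\psi\ra\big|\le c\ve|\nabla\psi|.
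\end{equation*}
\end{lem}

\begin{proof}
We may assume that $k=\dim H\ge1$, and we compute at a given point $z$.
Choose a basis $X_1,\dots,X_k$ of $H$ such that $G(z)$ is the unit matrix
and the vectors $X_a(z)$ are pairwise orthogonal.
Let $\beta_a=\ve^2|\nabla X_a|^2$, so that $|X_a|^2=1-\beta_a$.
We arrange that $\beta=\beta_1$ is the largest of the $\beta_a$.
Then
\begin{equation}\label{logdet}
  -\Delta w_H=-\tfrac12\sum_a\Delta G_{aa}-\tfrac12\sum_{a,b}|\nabla G_{ab}|^2.
\end{equation}
Bochner's formula for Killing fields reads $-\frac12\Delta|X|^2=|\nabla X|^2+|X|^2$.
Together with \eqref{kill}, it gives
\begin{equation*}
  -\tfrac12\Delta G_{aa}\ge|\nabla X_a|^2+1-c(\beta+\ve^2).
\end{equation*}
Set $Y_{ab}=\nabla_{X_a}X_b$.
Since $H$ is abelian, $Y_{ab}=Y_{ba}$, and therefore $\nabla\la X_a,X_b\ra=-2Y_{ab}$.
By \eqref{kill},
\begin{equation}\label{gradg}
  |\nabla G_{ab}+2Y_{ab}|\le c\ve\sqrt\beta.
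\end{equation}
We also have $|Y_{ab}|\le\sqrt\beta/\ve$.
Hence \eqref{logdet} yields
\begin{equation}\label{surplus}
  -\Delta w_H\ge k+\sum_b|\nabla X_b|^2-2\sum_{a,b}|Y_{ab}|^2-c(\beta+\ve^2).
\end{equation}

The error $c\beta$ need not be small, but it is absorbed by the two sums.
Indeed, $\la Y_{ab},X_d\ra$ is symmetric in $a,b$ and skew-symmetric in $a,d$, so it vanishes.
Thus the skew-symmetric endomorphism $\nabla X_b$ maps the span of the $X_a(z)$
into its orthogonal complement. It follows that
\begin{equation}\label{kato}
  |\nabla X_b|^2\ge2\sum_{a\,:\,\beta_a<1}\frac{|Y_{ab}|^2}{1-\beta_a}.
\end{equation}
Note that $Y_{ab}=0$ if $\beta_a=1$.
We claim that
\begin{equation}\label{kato2}
  (1-\beta)|\nabla X_1|^2+\sum_{b\ge2}|\nabla X_b|^2\ge2\sum_{a,b}|Y_{ab}|^2.
\end{equation}
If $\beta=1$, then all $Y_{1b}$ vanish, and \eqref{kato2} is clear from \eqref{kato}.
If $\beta<1$, then \eqref{kato} bounds the left hand side from below by
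\begin{equation*}
  2|Y_{11}|^2+2\Big(1-\beta+\frac1{1-\beta}\Big)\sum_{b\ge2}|Y_{1b}|^2+2\sum_{a,b\ge2}|Y_{ab}|^2,
\end{equation*}
and the term in brackets is at least $2$.
This proves \eqref{kato2}.
Since $\beta|\nabla X_1|^2=\beta^2/\ve^2$, we get from \eqref{surplus} that
\begin{equation*}
  -\Delta w_H\ge k+\beta^2/\ve^2-c\beta-c\ve^2\ge k-(c^2/4+c)\ve^2.
\end{equation*}

Finally, $X_a\psi=0$ implies $\nabla^2\psi(X_a,X_a)=-\la Y_{aa},\nabla\psi\ra$.
Since $\nabla w_H=\frac12\sum_a\nabla G_{aa}$, the second assertion follows from \eqref{gradg}.
\end{proof}

The subspaces of $\mathfrak k$ form a finite union of Grassmannians.
Fix a point $o\in B$ and normalize $w_H(o)=0$.
Then $w_H(z)$ is smooth in $(H,z)$,
so that averages over $H$ may be differentiated under the integral sign.

\begin{lem}\label{lemmax}
Let $u=e^{\psi/2}$ solve $\Delta u=\alpha u$ on $B$, where $\alpha\in\R$.
Let $\nu$ be a probability measure on the set of subspaces of $\mathfrak k$
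such that $\nu$-almost every $H$ is abelian and annihilates $u$.
Set $\kappa=\int\dim H\,d\nu$ and $w=\int w_H\,d\nu$.
If
\begin{equation*}
  \Phi=\tfrac12|\nabla\psi|^2+2\psi+2w
\end{equation*}
has a local maximum at the interior point $o$, then
\begin{equation*}
  4\alpha\ge2\kappa-\kappa^2-c_1\ve\big(1+|\nabla\psi(o)|^2\big),
\end{equation*}
where $c_1$ depends only on $n$ and the bounds for $|\Rm|$ and $|\nabla\Rm|$.
\end{lem}

\begin{proof}
Let $\mathcal Lf=-\Delta f+\la\nabla\psi,\nabla f\ra$.
The equation for $u$ is equivalent to
\begin{equation*}
  -\Delta\psi=-2\alpha-\tfrac12|\nabla\psi|^2.
\end{equation*}
From this and Bochner's formula, we obtain
\begin{equation*}
  \mathcal L(2\psi)=|\nabla\psi|^2-4\alpha
  \quad\text{and}\quad
  \mathcal L\big(\tfrac12|\nabla\psi|^2\big)=|\nabla^2\psi|^2-|\nabla\psi|^2.
\end{equation*}
The tensor $h=\int h_H\,d\nu$ is positive semidefinite of trace at most $\kappa$, so $|h|\le\kappa$.
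By Lemma \ref{lemorb},
\begin{align*}
  \mathcal L\Phi
  &\ge|\nabla^2\psi|^2+2\la h,\nabla^2\psi\ra+2\kappa-4\alpha-c_1\ve(1+|\nabla\psi|^2) \\
  &\ge-\kappa^2+2\kappa-4\alpha-c_1\ve(1+|\nabla\psi|^2).
\end{align*}
At a local maximum, $\mathcal L\Phi\le0$.
\end{proof}

\section{Short loops}
\label{secloop}

From now on, $M$ is a complete $n$-manifold with $\Ric=-g$.
We fix $\Lambda>0$ and say that $x\in M$ is \emph{regular} if $|\Rm|\le\Lambda$ on $B(x,1)$.
We also fix $0<\ve\le1$ and $0<\kappa<1$.
In this and the next section, $C$ denotes constants which depend only on $n,\Lambda,\ve,\kappa$.

At a regular point $x$, we use the local covering $\pi=\exp_x$ described in Appendix \ref{app}.
Thus $B\subseteq T_xM=\R^n$ is the closed ball about $0$ of a small radius $r=r(n,\Lambda)$,
endowed with the metric $\pi^*g$.
A \emph{deck map} $\gamma$ is a local isometry with $\pi\gamma=\pi$.
It is determined by its \emph{jet}
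\begin{equation*}
  j\gamma=(\gamma(0),d\gamma_0-\id)\in E=\R^n\oplus\R^{n\times n}.
\end{equation*}
We denote by $\Gamma_x$ the finite set of deck maps with $|j\gamma|<\delta$,
with $\delta$ as in Lemma \ref{lemdeck}.

For a geodesic loop $\omega$ of length $\ell(\omega)$ and holonomy $P_\omega$, we call
\begin{equation*}
  |\omega|=\big(\ell(\omega)^2+\ve^2|P_\omega-\id|^2\big)^{1/2}
\end{equation*}
the \emph{size} of $\omega$.
Let $s(x)$ be the infimum of the sizes of the non-constant geodesic loops at $x$.
With $\varphi(a)=\max\{1-a,0\}$, we set
\begin{equation}\label{theta}
  \theta(x,t)=\sum\nolimits_\omega\varphi(e^{-t}|\omega|)\ge1,
\end{equation}
where $\omega$ runs over all geodesic loops at $x$, including the constant one.

Let $x$ be regular and $z\in B$.
Each $\gamma\in\Gamma_x$ defines a geodesic loop at $\pi z$, whose size we denote by $|\gamma|_z$.
By Lemma \ref{lemdeck},
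\begin{equation}\label{compar}
  C^{-1}|j\gamma|\le|\gamma|_z\le C|j\gamma|,
\end{equation}
and there is a constant $t_0=t_0(n,\Lambda,\ve)<0$ such that
\begin{equation}\label{theta2}
  \theta(\pi z,t)=\sum_{\gamma\in\Gamma_x}\varphi(e^{-t}|\gamma|_z)
  \quad\text{for all $t\le t_0$.}
\end{equation}
In particular, $\theta(\pi z,t)$ is continuous in $(z,t)$ for $t\le t_0$.

\begin{lem}\label{lemcount}
Let $x$ be regular,
and let $n_x(t)$ be the number of $\gamma\in\Gamma_x$ with $|j\gamma|\le e^t$. Then:
\begin{enumerate}
\item $n_x(t+1)\le Cn_x(t)$ for all $t\in\R$.
\item $C^{-1}n_x(t)\le\theta(\pi z,t)\le Cn_x(t)$ for all $z\in B$ and $t\le t_0$.
\item $\theta(x,t)\ge C^{-1}e^t/s(x)$ for all $t\le t_0$.
\item $s(x)\to0$ as $\vol B(x,1)\to0$, uniformly in $M$ and $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $e^t<\delta$.
By Lemma \ref{lemdeck}, we have $|j(\gamma^{-1}\gamma')|\le e^t$
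whenever $|j\gamma-j\gamma'|\le e^t/C$.
Hence a subset of $E$ of diameter $e^t/C$ contains at most $n_x(t)$ jets of elements of $\Gamma_x$.
The ball of radius $e^{t+1}$ is covered by a bounded number of such subsets.

(2) By \eqref{compar} and \eqref{theta2},
$\frac12n_x(t-C)\le\theta(\pi z,t)\le n_x(t+C)$. Now apply (1).

(3) We may assume that $s(x)<e^t$.
Then $s(x)=|\gamma|_0$ for some $\gamma\in\Gamma_x$.
By Lemma \ref{lemdeck} and induction,
\begin{equation*}
  |j(\gamma^k)-k\,j\gamma|\le Ck^2|j\gamma|^2\le\tfrac12k|j\gamma|
\end{equation*}
as long as $k|j\gamma|$ stays below a small constant.
In this range, the powers $\gamma^k$ with $k\ge1$ are non-trivial, hence pairwise distinct,
and $|\gamma^k|_0\le Cks(x)$.
Each power with $|\gamma^k|_0\le e^t/2$ contributes at least $1/2$ to $\theta(x,t)$.

(4) The volume of $B$ is at least $1/C$, and $\pi(B)\subseteq B(x,1)$.
Hence some point $y$ has at least $1/(C\vol B(x,1))$ preimages in $B$.
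Lift an orthonormal frame at $y$ to all of them.
If $\vol B(x,1)$ is small, two of the lifted frames are close to each other.
They determine a non-constant geodesic loop at $y$ of small size.
By Lemma \ref{lemdeck}, the corresponding deck map has a small non-zero jet,
and so $s(x)$ is small.
\end{proof}

We can now define the substitute for $\log|X|$ in \eqref{model}.
For $L\ge1$, let
\begin{equation}\label{defw}
  F(x,\tau)=\kappa\tau-\frac1L\int_\tau^{\tau+L}\log\theta(x,t)\,dt
  \quad\text{and}\quad
  W(x)=\max_{\tau\le t_0-L}F(x,\tau).
\end{equation}
The maximum exists since $F(x,\tau)\le\kappa\tau$.

\begin{lem}\label{lemw}
Let $x$ be regular. Then, with constants independent of $L$:
\begin{enumerate}
\item $W$ is continuous near $x$, and $|W(\pi z)-W(x)|\le C$ for all $z\in B$.
\item If $s(x)\le e^{t_0}$ and $W(x)=F(x,\tau)$, then $\tau\le\log s(x)+CL$.
\end{enumerate}
\end{lem}

\begin{proof}
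(1) The bound follows from Lemma \ref{lemcount}(2).
Since $F\le\kappa\tau$, the maximum in \eqref{defw} may then be taken
over a fixed compact interval, for all points in $\pi(B)$. This gives continuity.

(2) Write $s=s(x)$.
We have $\theta(x,t)=1$ for $t\le\log s$, and therefore $W(x)\ge\kappa(\log s-L)$.
By Lemma \ref{lemcount}(3), $F(x,\tau)\le\kappa\tau-(\tau-\log s)+C$.
Hence $(1-\kappa)(\tau-\log s)\le\kappa L+C$.
\end{proof}

The following lemma links $W$ to the functions $w_H$ of Section \ref{secorb}.

\begin{lem}\label{lemlim}
Let $x_i\in M_i$ be regular points and $L_i\ge1$ be numbers with
\begin{equation*}
  s_i=s(x_i)\to0,\qquad L_i\to\infty,\qquad L_i/\log s_i\to0.
\end{equation*}
Define $F_i$ and $W_i$ by \eqref{defw} with $L=L_i$,
and choose $\tau_i$ with $W_i(x_i)=F_i(x_i,\tau_i)$.
Assume that the metrics $\pi_i^*g_i$ converge smoothly
and that $u_i\circ\pi_i\to u$ in $C^1(B)$, for some functions $u_i$ on $B(x_i,1)$.
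Let $\mathfrak k$ be the space of Killing fields of the limit metric on $B$.
Then there is a probability measure $\nu$ on the set of subspaces of $\mathfrak k$ such that:
\begin{enumerate}
\item $\nu$-almost every $H$ is abelian and annihilates $u$.
\item $\int\dim H\,d\nu=\kappa$.
\item Along a subsequence, and with the normalization $w_H(0)=0$,
\begin{equation*}
  F_i(\pi_iz,\tau_i)-F_i(x_i,\tau_i)\to\int w_H(z)\,d\nu(H)\quad\text{for all $z\in B$.}
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
We view $\mathfrak k$ as a subspace of $E$ via $X\mapsto(X(0),dX_0)$.
Set $I_i=[\tau_i,\tau_i+L_i]$.
By Lemma \ref{lemw}(2), we have $e^t\le s_ie^{CL_i}$ for $t\in I_i$. Hence
\begin{equation}\label{window}
  e^t\to0\quad\text{and}\quad e^{2t}/s_i\to0,\quad\text{uniformly for $t\in I_i$.}
\end{equation}

{\sc Step 1:} \emph{Construction of $\nu$.}
For $t\in\R$, define a measure on $E$ by
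\begin{equation*}
  m_{i,t}=\frac1{\Theta_i(t)}\sum_{\gamma\in\Gamma_{x_i}}\delta_{e^{-t}j\gamma},
  \quad\text{where}\quad
  \Theta_i(t)=\sum_{\gamma\in\Gamma_{x_i}}\varphi(e^{-t}|j\gamma|).
\end{equation*}
By Lemma \ref{lemcount}(1), $\Theta_i(t)$ is comparable with $n_{x_i}(t)$.
Moreover, the $m_{i,t}$-measure of any given ball about $0$
lies between two positive constants which do not depend on $i$ and $t$.
Hence the closure $\mathcal M$ of the set of all $m_{i,t}$ in the vague topology is compact and metrizable.

For $m\in\mathcal M$, let $Sm$ be the image of $m$ under $X\mapsto X/e$,
normalized so that $\varphi(|X|)$ has integral one.
The map $S$ is continuous, and $Sm_{i,t}=m_{i,t+1}$. In particular, $S$ maps $\mathcal M$ to itself.
Let $\nu_i$ be the distribution of $m_{i,t}$ when $t$ is uniformly distributed in $I_i$.
After passing to a subsequence, $\nu_i$ converges weakly to a probability measure $\nu$ on $\mathcal M$.
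The total variation of $S_*\nu_i-\nu_i$ is at most $2/L_i$, so $\nu$ is $S$-invariant.

{\sc Step 2:} \emph{Each $m\in\supp\nu$ is a Haar measure on a closed additive subgroup
$H\subseteq\mathfrak k$ whose elements commute and annihilate $u$.}
Along a subsequence, $m=\lim m_{i,t_i}$ with $t_i\in I_i$.
Let $\sigma_i=e^{t_i}$ and $H=\supp m$.
For any $X\in H$, there are $\gamma_i\in\Gamma_{x_i}$ with $j\gamma_i/\sigma_i\to X$.
By Lemma \ref{lemkill}, $X$ is a Killing field, and $Xu=0$.

By Lemma \ref{lemdeck}, left multiplication by $\gamma_i^{\pm1}$ changes $j\gamma/\sigma_i$ by $\pm X+o(1)$,
uniformly for bounded $j\gamma/\sigma_i$.
Since these two multiplications are inverse to each other, $m$ is invariant under translation by $X$.
Thus $H$ is a non-empty subset of the closed group of all translations which preserve $m$.
It is also invariant under this group, and hence is equal to it.

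Let $X'=\lim j\gamma_i'/\sigma_i$ be a second element of $H$.
By Lemma \ref{lemdeck}, the jet of $(\gamma_i'\gamma_i)^{-1}\gamma_i\gamma_i'$ is $O(\sigma_i^2)$.
By \eqref{compar} and \eqref{window}, the size of this deck map at $0$ is less than $s_i$ for large $i$.
Therefore $\gamma_i\gamma_i'=\gamma_i'\gamma_i$, and Lemma \ref{lemkill} gives $[X,X']=0$.

{\sc Step 3:} \emph{For $\nu$-almost every $m$, the group $H$ is a linear subspace.}
By the Poincar\'e recurrence theorem,
$\nu$-almost every $m$ is the limit of a subsequence of $S^km$, $k\to\infty$.
The measure $S^km$ is invariant under $e^{-k}H$.
Every vector in the linear span of $H$ is the limit of a sequence of vectors $X_k\in e^{-k}H$.
Hence $m$ is invariant under the span of $H$, which therefore equals $H$.

For such $m$, the subspace $H$ determines $m$, and we regard $\nu$ as a measure on subspaces.
This proves (1).

{\sc Step 4:} \emph{Proof of (2) and (3).}
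Fix $z\in B$ and $b\in\{-1,0,1\}$, and extend the norm \eqref{normz} from $\mathfrak k$ to $E$.
By Lemma \ref{lemkill}, we have $e^{-t}\big||\gamma|_z-|j\gamma|_z\big|\to0$ as $i\to\infty$,
uniformly for $t\in I_i$ and bounded $e^{-t}j\gamma$.
With \eqref{compar} and \eqref{theta2}, it follows that
\begin{equation*}
  \log\frac{\theta(\pi_iz,t+b)}{\Theta_i(t)}=f_{z,b}(m_{i,t})+o(1),
\end{equation*}
uniformly for $t\in I_i$, where
\begin{equation*}
  f_{z,b}(m)=\log\int\varphi(e^{-b}|X|_z)\,dm(X).
\end{equation*}
The function $f_{z,b}$ is continuous on $\mathcal M$.
If $m$ is a Lebesgue measure on a subspace $H\subseteq\mathfrak k$,
then a linear change of variables gives
\begin{equation*}
  f_{z,b}(m)-f_{0,0}(m)=b\dim H-w_H(z).
\end{equation*}
Averaging over $t\in I_i$, we conclude that
\begin{equation*}
  F_i(\pi_iz,\tau_i+b)-F_i(x_i,\tau_i)
  \to b\Big(\kappa-\int\dim H\,d\nu\Big)+\int w_H(z)\,d\nu.
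\end{equation*}
For $b=0$, this is (3).
By \eqref{window}, $\tau_i+1\le t_0-L_i$ for large $i$.
Hence the left hand side is non-positive for $z=0$ and $b=\pm1$, by the choice of $\tau_i$.
This gives (2).
\end{proof}

\section{The bottom of the spectrum of the thin part}
\label{secthin}

\begin{proof}[Proof of Theorem \ref{thin}]
We may assume that $\lambda>0$.
Suppose that the assertion fails.
Then there are $\Omega_i\subseteq M_i$ which satisfy the assumptions
with $v_i\to0$ and $R_i\to\infty$, but have $\lambda_0(\Omega_i)<\lambda$.
We may assume that $\Omega_i$ is relatively compact.
We take $i$ large and omit it from the notation until Step 4.

{\sc Step 1:} \emph{A ground state.}
Set
\begin{equation*}
  \rho=d(\cdot,\Omega)\quad\text{and}\quad V=\rho/\sqrt R.
\end{equation*}
The potential $V$ varies slowly, and it will keep maximum points away from the boundary.
Choose a compact domain with smooth, possibly empty, boundary
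which is contained in $\{\rho\le R-2\}$ and contains $\{\rho\le R-3\}$ in its interior.
Since $V=0$ on $\Omega$, it has a component $D$
on which the first Dirichlet eigenvalue $\mu$ of $\Delta+V$ satisfies $0\le\mu<\lambda$.
Let $u=e^{\psi/2}$ be a positive first eigenfunction.
It is $C^2$ in the interior of $D$, where
\begin{equation}\label{eqpsi}
  -\Delta\psi+\tfrac12|\nabla\psi|^2=2(V-\mu),
\end{equation}
and $\psi\to-\infty$ at $\partial D$.
All points of $D$ are regular.
By Lemma \ref{lemgrad}, there is a constant $c_0=c_0(n,\Lambda)$ such that
\begin{equation}\label{gradpsi}
  |\nabla\psi|^2\le c_0(1+V)\quad\text{on $D'=D\cap\{\rho\le R-4\}$.}
\end{equation}

Let $c_1=c_1(n,\Lambda)$ be the constant of Lemma \ref{lemmax}
for the curvature bounds which hold on local coverings at regular points.
Since $4\lambda<1$, we can fix $0<\kappa<1$ and $0<\ve\le1$, independently of $i$, such that
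\begin{equation}\label{choice}
  c_1(1+c_0)\ve<2\kappa-\kappa^2-4\lambda.
\end{equation}
By Lemma \ref{lemcount}(4), $\sup_Ds\to0$ as $i\to\infty$.
We define $F$ and $W$ by \eqref{defw} with $L=|\log\sup_Ds|^{1/2}$.

{\sc Step 2:} \emph{At a maximum point $p$ of $\psi+W$, we have $V(p)\le C$.}
Such a point exists and lies in the interior of $D$.
Let $\pi$ be the local covering at $p$.
By Lemma \ref{lemw}(1), we have $\psi(\pi z)\le\psi(p)+C$ for all $z\in B$ with $\pi z\in D$.
Therefore
\begin{equation*}
  z\mapsto\psi(\pi z)-(C+1)|z|^2/r^2
\end{equation*}
attains its maximum at an interior point $z$ of $B$, with $\pi z$ in the interior of $D$.
At $\pi z$, both $|\nabla\psi|$ and $-\Delta\psi$ are bounded from above by a constant.
By \eqref{eqpsi}, so is $V$.
Hence $V(p)\le C_1$, with $C_1$ independent of $i$.
In particular, $\rho(p)\le C_1\sqrt R$, and so $p\in D'$.

{\sc Step 3:} \emph{The base point.}
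Let $x$ be a maximum point of
\begin{equation*}
  \Psi=\tfrac12|\nabla\psi|^2+2\psi+2W-c_0V
\end{equation*}
on the compact set $D'$.
By \eqref{gradpsi} and Step 2,
\begin{equation*}
  2(\psi+W)(p)-c_0C_1\le\Psi(p)\le\Psi(x)\le2(\psi+W)(p)+\tfrac12c_0(1-V(x)).
\end{equation*}
Thus $V(x)\le1+2C_1$.
Hence $\rho(x)\le(1+2C_1)\sqrt R$, and $B(x,1)\subseteq D'$.

{\sc Step 4:} \emph{The limit.}
Let $\pi_i$ be the local covering at the point $x_i$ from Step 3, and normalize $u_i(x_i)=1$.
Pass to a subsequence along which the metrics $\pi_i^*g_i$ converge smoothly,
$\mu_i\to\mu_\infty\le\lambda$, and $V_i(x_i)\to V_\infty\ge0$.
Since the Lipschitz constant of $V_i$ tends to zero,
$V_i\circ\pi_i$ converges uniformly to the constant $V_\infty$.
By \eqref{gradpsi} and elliptic estimates, we may also assume
that $u_i\circ\pi_i$ converges in $C^1(B)$ to a positive function $u=e^{\psi/2}$.
It satisfies
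\begin{equation*}
  \Delta u=(\mu_\infty-V_\infty)u
  \quad\text{and}\quad
  |\nabla\psi(0)|^2\le c_0(1+V_\infty).
\end{equation*}

By the choice of $L_i$, Lemma \ref{lemlim} applies.
Let $\tau_i$ and $\nu$ be as in that lemma, and set $w=\int w_H\,d\nu$.
For any $z\in B$, we have $\Psi_i(\pi_iz)\le\Psi_i(x_i)$ and
\begin{equation*}
  F_i(\pi_iz,\tau_i)-F_i(x_i,\tau_i)\le W_i(\pi_iz)-W_i(x_i).
\end{equation*}
Passing to the limit, we see that $\frac12|\nabla\psi|^2+2\psi+2w$ attains its maximum over $B$ at $0$.
Lemma \ref{lemmax} now gives
\begin{equation*}
  4(\mu_\infty-V_\infty)\ge2\kappa-\kappa^2-c_1(1+c_0)\ve\,(1+V_\infty).
\end{equation*}
By \eqref{choice}, we have $c_1(1+c_0)\ve<1$, and hence
\begin{equation*}
  4\mu_\infty\ge2\kappa-\kappa^2-c_1(1+c_0)\ve>4\lambda.
\end{equation*}
This contradicts $\mu_\infty\le\lambda$.
\end{proof}

\section{End of proof of Theorem \ref{theo}}
\label{secend}

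We first turn a lower bound for $\lambda_0$ into a count of eigenvalues.

\begin{lem}\label{lemend}
Let $M$ be a complete $n$-manifold with $\Ric=-g$ and $P\subseteq M$ be finite.
Let $0\le\lambda<\lambda'\le1/4$ and $R_0>0$,
and assume that $\Omega=\{d(\cdot,P)>R_0\}$ satisfies $\lambda_0(\Omega)\ge\lambda'$. Then
\begin{equation*}
  N(M,\lambda)\le C(n,R_0,\lambda,\lambda')\,|P|.
\end{equation*}
\end{lem}

\begin{proof}
Let $\eta=(\lambda'-\lambda)/2$ and $d=d(\cdot,P)$.
Choose $R_1=R_1(R_0,\eta)$ and a Lipschitz function $\zeta\colon M\to[0,\pi/2]$ such that
$\zeta=0$ on $\{d\le R_0+1\}$, $\zeta=\pi/2$ outside $K=\{d\le R_1\}$, and $|\nabla\zeta|^2\le\eta$.
For $f\in H^1(M)$, we have $f\sin\zeta\in H^1_0(\Omega)$ and
\begin{equation*}
  |\nabla f|^2=|\nabla(f\sin\zeta)|^2+|\nabla(f\cos\zeta)|^2-|\nabla\zeta|^2f^2.
\end{equation*}
Therefore
\begin{equation}\label{ims}
  \int_M|\nabla f|^2\ge(\lambda+\eta)\int_Mf^2-\int_Kf^2.
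\end{equation}
Let $0<\sigma\le1$, and let $Q$ be a maximal $\sigma$-separated subset of $K$.
By the Bishop--Gromov inequality, $|Q|\le C(n,R_1,\sigma)|P|$,
and the balls $B(q,\sigma)$, $q\in Q$, cover $K$ with multiplicity at most $C(n)$.
By Buser's Poincar\'e inequality (\cite{Bu1}; see \cite[Section 5.6]{SC}),
\begin{equation*}
  \int_{B(q,\sigma)}f^2\le C(n)\sigma^2\int_{B(q,\sigma)}|\nabla f|^2
\end{equation*}
if $f$ has mean zero on $B(q,\sigma)$.
If this is the case for all $q\in Q$, then \eqref{ims} gives
\begin{equation*}
  (1+C(n)\sigma^2)\int_M|\nabla f|^2\ge(\lambda+\eta)\int_Mf^2.
\end{equation*}
For small $\sigma=\sigma(n,\eta)$, the Rayleigh quotient therefore exceeds $\lambda$
on a subspace of $H^1(M)$ of codimension at most $|Q|$.
Hence $N(M,\lambda)\le|Q|$.
\end{proof}

The dimension four enters through the following theorem \cite[Theorem 0.8]{CT},
which does not assume a lower volume bound.

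\begin{thm}[Cheeger--Tian]\label{ct}
There are universal constants $\ve_0,\Lambda_0>0$ with the following property.
If $M$ is a complete four-manifold with $\Ric=-g$ and $\int_{B(x,1)}|\Rm|^2\le\ve_0$,
then $|\Rm|\le\Lambda_0$ on $B(x,1/2)$.
\end{thm}

Orientability plays no role here, since one may halve $\ve_0$ and pass to the orientation covering.

\begin{proof}[Proof of Theorem \ref{theo}]
We may assume that $\lambda\ge0$ and that $\mathcal E=\int_M|\Rm|^2$ is finite.
Fix $\lambda<\lambda'<1/4$,
and let $v$ and $R$ be given by Theorem \ref{thin} for $n=4$, $\Lambda_0$, and $\lambda'$.
We may assume that $v\le\ve_0$.
Let $P$ be a maximal $2$-separated subset of
\begin{equation*}
  Z=\Big\{x\in M\ \Big|\ \int_{B(x,1)}|\Rm|^2>v\Big\}.
\end{equation*}
The unit balls about the points of $P$ are disjoint, so $|P|\le\mathcal E/v$.

With the convention $|\Rm|^2=R_{ijkl}R^{ijkl}$, the Einstein equation implies $|\Rm|^2\ge8/3$.
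Hence $\vol B(x,1)\le v$ for all $x\notin Z$.
At these points we also have $|\Rm|(x)\le\Lambda_0$, by Theorem \ref{ct}.
Since $Z\subseteq\{d(\cdot,P)\le2\}$, Theorem \ref{thin} yields
\begin{equation}\label{final}
  \lambda_0\big(\{d(\cdot,P)>R+2\}\big)\ge\lambda'.
\end{equation}
Now Lemma \ref{lemend} gives $N(M,\lambda)\le C(\lambda)\mathcal E$.
If $M$ is closed, then $\mathcal E=32\pi^2\chi(M)$,
by the Chern--Gauss--Bonnet formula for Einstein metrics \cite[Chapter 6]{Be}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corvol}]
Argue as above, with $v$ and $R$ chosen for $n,\Lambda,\lambda'$
and with $Z=\{x\mid\vol B(x,1)>v\}$. Then $|P|\le\vol M/v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordec}]
Choose $a^2/4<\lambda'<1/4$, let $P$ be as in \eqref{final}, and write $d=d(\cdot,P)$.
The volume of $M$ is finite since $|\Rm|^2\ge8/3$.
Thus $\lambda_0(M)=0$, and $P$ is not empty.
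For $T>0$, consider the bounded Lipschitz function
\begin{equation*}
  f=\min\{1,\max\{d-R-3,0\}\}\,e^{a\min\{d,T\}/2}.
\end{equation*}
By \eqref{final},
\begin{equation*}
  \lambda'\int f^2\le\int|\nabla f|^2\le\frac{a^2}4\int f^2+C\vol\{d\le R+4\}.
\end{equation*}
The last volume is at most $C|P|$, by Bishop's inequality.
Letting $T\to\infty$, we obtain $\int_Me^{ad}\le C|P|\le C\mathcal E$, and the claim follows.
\end{proof}

\appendix
\section{On local coverings}
\label{app}

We record the standard facts about local coverings in the form used above;
compare \cite{BK} and \cite[Section 3]{Fu}.
All constants in this appendix depend only on $n$ and $\Lambda$.

Let $M$ be a complete $n$-manifold with $\Ric=-g$, and assume that $|\Rm|\le\Lambda$ on $B(x,1)$.
By the regularity theory of the Einstein equation,
each covariant derivative of $\Rm$ is uniformly bounded on $B(x,1/2)$.
Identify $T_xM$ isometrically with $\R^n$, and let $\pi=\exp_x$.
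On a ball $B_0\subseteq\R^n$ about $0$ of uniform radius $r_0<1/2$, the map $\pi$ is a local diffeomorphism.
The metric $\pi^*g$ on $B_0$ is uniformly equivalent to the Euclidean one
and uniformly bounded in each $C^k$.
In particular, any sequence of such metrics has a smoothly convergent subsequence.

Let $B$ be the closed ball of radius $r$ about $0$, and write $aB$ for the one of radius $ar$.
We choose $r=r(n,\Lambda)$ much smaller than $r_0$.
Then the exponential maps of $\pi^*g$ which occur below are diffeomorphisms onto convex balls.
They and their inverses have uniformly bounded derivatives, also with respect to the foot point.

A \emph{deck map} is a smooth map $\gamma\colon4B\to B_0$ with $\pi\gamma=\pi$ and $\gamma(0)\in3B$.
It is a local isometry and is determined by its value at one point.
As before, $j\gamma=(\gamma(0),d\gamma_0-\id)$.

\begin{lem}\label{lemdeck}
There are constants $\delta,C,C_k>0$ with the following properties.
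\begin{enumerate}
\item Any deck map satisfies $\|\gamma-\id\|_{C^k}\le C_k|j\gamma|$.
If $|j\gamma|<\delta$, then $d(z,\gamma z)<r$ for all $z\in B$.
\item For $z\in B$, the geodesic loops $\omega$ at $\pi z$ of length less than $r$
correspond bijectively to the deck maps $\gamma$ with $d(z,\gamma z)<r$.
Here $\omega$ is the projection of the segment from $z$ to $\gamma z$, and
\begin{equation*}
  C^{-1}|j\gamma|\le\ell(\omega)+|P_\omega-\id|\le C|j\gamma|.
\end{equation*}
\item If $|j\gamma|,|j\gamma'|<\delta$,
then $\gamma\gamma'$ and $\gamma^{-1}\gamma'$ are defined on $2B$ and extend to deck maps. Moreover,
\begin{equation*}
  |j(\gamma\gamma')-j\gamma-j\gamma'|\le C|j\gamma||j\gamma'|
  \quad\text{and}\quad
  |j(\gamma^{-1}\gamma')|\le C|j\gamma-j\gamma'|.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
For any $z\in B$, a deck map satisfies
\begin{equation}\label{expf}
  \gamma=\exp_{\gamma z}\circ\,d\gamma_z\circ\exp_z^{-1}.
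\end{equation}
The right hand side depends smoothly on $(\gamma z,d\gamma_z)$ and is the identity at $(z,\id)$.
This proves (1).
It also shows that the $1$-jets of $\gamma-\id$ at $0$ and at $z$ have comparable norms.

Conversely, if $\pi z'=\pi z$ and $d(z,z')<r$,
then \eqref{expf} with $\gamma z=z'$ and $d\gamma_z=d\pi_{z'}^{-1}d\pi_z$ defines a deck map.
This gives the bijection in (2) and the extensions in (3).
Under $d\pi_z$, the holonomy $P_\omega$ corresponds to $d\gamma_z^{-1}\circ P$,
where $P$ is parallel translation along the segment from $z$ to $\gamma z$.
In coordinates, $P=\id+O(\ell(\omega))$. The estimate in (2) follows.

The first estimate in (3) follows from the chain rule and (1) with $k=2$.
For the second, note that $j(\gamma^{-1}\gamma')$ is a uniformly Lipschitz function of $j\gamma'$
which vanishes at $j\gamma$.
\end{proof}

\begin{lem}\label{lemkill}
Let $\pi_i$ be local coverings such that $\pi_i^*g_i$ converges smoothly.
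Let $\gamma_i$ be deck maps and $\sigma_i\to0$ be positive numbers such that $j\gamma_i/\sigma_i$ converges.
Then $(\gamma_i-\id)/\sigma_i$ converges smoothly to a Killing field $X$ of the limit metric. Moreover:
\begin{enumerate}
\item $|\gamma_i|_z/\sigma_i\to|X|_z$ for all $z\in B$.
\item If $u_i\circ\pi_i\to u$ in $C^1(B)$, then $Xu=0$.
\item If $X'$ arises in the same way from $\gamma_i'$ and the same $\sigma_i$,
and if $\gamma_i\gamma_i'=\gamma_i'\gamma_i$ for large $i$, then $[X,X']=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lemdeck}(1), the sequence $(\gamma_i-\id)/\sigma_i$ is bounded in each $C^k$.
Dividing $\gamma_i^*\pi_i^*g_i-\pi_i^*g_i=0$ by $\sigma_i$ shows
that every subsequential limit is a Killing field.
Since a Killing field is determined by its $1$-jet at $0$, the whole sequence converges.

In the notation of the previous proof, we have
\begin{equation*}
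  d(z,\gamma_iz)=\sigma_i|X(z)|+o(\sigma_i)
  \quad\text{and}\quad
  (d\gamma_i)_z^{-1}\circ P=\id-\sigma_i\nabla X(z)+o(\sigma_i).
\end{equation*}
This gives (1).
Assertion (2) follows from the invariance of $u_i\circ\pi_i$ under $\gamma_i$.
Finally, $(\gamma_i\gamma_i'-\gamma_i'\gamma_i)/\sigma_i^2\to dX(X')-dX'(X)=[X',X]$, which gives (3).
\end{proof}

\begin{lem}\label{lemgrad}
If $u>0$ solves $\Delta u=qu$ on $B(x,1)$ with $|q|\le Q$, then $|\nabla\log u|^2(x)\le C(1+Q)$.
\end{lem}

\begin{proof}
Lift $u$ to the ball of radius $r/\sqrt{1+Q}$ about $0$, and rescale this ball to unit size.
The equation then has uniformly controlled coefficients.
Apply the Harnack inequality and the interior gradient estimate \cite[Chapter 8]{GT}.
\end{proof}

\begin{thebibliography}{BMM}

\bibitem[BMM]{BMM}
W. Ballmann, H. Matthiesen, and S. Mondal,
Small eigenvalues of closed surfaces.
\emph{J. Differential Geom.} 103 (2016), 1--13.

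\bibitem[BP]{BP}
W. Ballmann and P. Polymerakis,
Small eigenvalues of negatively curved manifolds with finite volume.
Preprint, arXiv:2610.34337.

\bibitem[Be]{Be}
A. L. Besse, \emph{Einstein manifolds}. Springer, 1987.

\bibitem[BL]{BL}
C. B\"ohm and R. A. Lafuente,
Non-compact Einstein manifolds with symmetry.
\emph{J. Amer. Math. Soc.} 36 (2023), 591--651.

\bibitem[Bu1]{Bu1}
P. Buser, A note on the isoperimetric constant.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 213--230.

\bibitem[Bu2]{Bu2}
P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}. Birkh\"auser, 1992.

\bibitem[BCD]{BCD}
P. Buser, B. Colbois, and J. Dodziuk,
Tubes and eigenvalues for negatively curved manifolds.
\emph{J. Geom. Anal.} 3 (1993), 1--26.

\bibitem[BK]{BK}
P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds}. Ast\'erisque 81, 1981.

\bibitem[CT]{CT}
J. Cheeger and G. Tian,
Curvature and injectivity radius estimates for Einstein 4-manifolds.
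\emph{J. Amer. Math. Soc.} 19 (2006), 487--525.

\bibitem[CdV]{CdV}
Y. Colin de Verdi\`ere,
Construction de laplaciens dont une partie finie du spectre est donn\'ee.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 599--615.

\bibitem[Fu]{Fu}
K. Fukaya,
A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters.
\emph{J. Differential Geom.} 28 (1988), 1--21.

\bibitem[GT]{GT}
D. Gilbarg and N. S. Trudinger,
\emph{Elliptic partial differential equations of second order}. Second edition, Springer, 1983.

\bibitem[Ha]{Ha}
U. Hamenst\"adt,
Small eigenvalues and thick-thin decomposition in negative curvature.
\emph{Ann. Inst. Fourier} 69 (2019), 3065--3093.

\bibitem[Lo]{Lo}
J. Lohkamp, Discontinuity of geometric expansions.
\emph{Comment. Math. Helv.} 71 (1996), 213--228.

\bibitem[NT]{NT}
A. Naber and G. Tian,
Geometric structures of collapsing Riemannian manifolds II.
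\emph{J. Reine Angew. Math.} 744 (2018), 103--132.

\bibitem[OR]{OR}
J.-P. Otal and E. Rosas,
Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$.
\emph{Duke Math. J.} 150 (2009), 101--115.

\bibitem[Pe]{Pe}
G. Perelman,
The entropy formula for the Ricci flow and its geometric applications.
Preprint, arXiv:math/0211159.

\bibitem[Ro]{Ro}
X. Rong, A Bochner theorem and applications.
\emph{Duke Math. J.} 91 (1998), 381--392.

\bibitem[Sa]{SC}
L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}. Cambridge University Press, 2002.

\bibitem[Sc]{Sc}
P. Schmutz, Small eigenvalues on Y-pieces and on Riemann surfaces.
\emph{Comment. Math. Helv.} 65 (1990), 603--614.

\end{thebibliography}

\end{document}
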